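\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{question}[theo]{Question}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\td}{\mathrm{td}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Kum}{\mathrm{Kum}}

\title{Higher Bogomolov inequalities and the Milnor genus of hyper-K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
We prove that the Milnor genus of any hyper-K\"ahler manifold of dimension $2n$ with $b_2\geq 5$ is zero or has sign $(-1)^n$, and that it is nonzero if the manifold contains a Lagrangian $\BP^n$ whose lines have negative square. More generally, we show that $(-1)^k\int \ch_{2k}\,\omega^{2n-2k}\geq 0$ for every $k$ and every K\"ahler class $\omega$. This holds for the tangent bundle and, after normalizing the Chern character, for all stable bundles whose discriminant stays of Hodge type under deformation. The proof combines Frobenius pull-backs with automorphisms of positive entropy.
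\end{abstract}

\section{Introduction}
Let $X$ be a compact irreducible hyper-K\"ahler manifold of dimension $2n$, with Beauville--Bogomolov form $q$. Its odd Chern classes vanish rationally, so its complex cobordism class lies in the ring ${\rm MU}^*({\rm pt})_{\rm even}$ of rational cobordism classes whose Chern numbers involving an odd Chern class are zero. The indecomposable part of this class is measured by the Milnor genus
\[M(X)=\int_X\ch_{2n}(T_X).\]
Manifolds $X_1,X_2,\ldots$ of dimensions $2,4,\ldots$ with classes in this ring generate it freely exactly when all the $M(X_i)$ are nonzero.

Oberdieck, Song and Voisin \cite{OSV} computed $M$ for the Hilbert schemes $S^{[n]}$ of a $K3$ surface and for the generalized Kummer varieties $\Kum_n(A)$. In both cases the sign is $(-1)^n$, and they asked whether this is so for every hyper-K\"ahler manifold. They settled the case of dimension $4$, using Guan's bound on $b_2$.

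The question has an analogue in each degree. If a class $c\in H^{4k}(X,\BR)$ remains of type $(2k,2k)$ on all small deformations of $X$, then it has a generalized Fujiki constant $C(c)$, defined by
\begin{equation}\label{eqfujiki}
\int_X c\cdot\alpha^{2n-2k}=C(c)\,q(\alpha)^{n-k}\quad\text{for all }\alpha\in H^2(X,\BR).
\end{equation}
For $k=n$ this is just the integral of $c$. It is classical that $C(\ch_2(T_X))<0$. The positivity of $C(\ch_4(T_X))$ was predicted, in connection with bounds on $b_2$, by Beckmann and Song \cite{BS} and by Sawon \cite{Saw}, who also made further sign conjectures for curvature invariants. Inequalities for Segre classes were recently used to bound $b_2$ in dimension $6$ \cite{FWWZ}. We know of no result on the sign of $C(\ch_{2k}(T_X))$ for $k\geq3$ that applies beyond the known deformation types. Our main result is the following.

\begin{theo}\label{theotangent}
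Let $X$ be a hyper-K\"ahler manifold of dimension $2n$ with $b_2(X)\geq5$. Then
\[(-1)^kC(\ch_{2k}(T_X))\geq0\quad\text{for all }0\leq k\leq n.\]
In particular $(-1)^nM(X)\geq 0$.
\end{theo}

These inequalities are not special to the tangent bundle. For a vector bundle $E$ of rank $r$, write
\[\kappa(E)=\ch(E)\,e^{-c_1(E)/r},\qquad \Delta(E)=-2r\,\kappa_2(E).\]

\begin{theo}\label{theobundle}
Let $X$ be as in Theorem \ref{theotangent}. Let $E$ be a holomorphic vector bundle on $X$ which is slope stable for some K\"ahler class, and assume that $\Delta(E)$ remains of type $(2,2)$ on all small deformations of $X$. Then for every K\"ahler class $\omega$ and all $0\leq k\leq n$,
\[(-1)^k\int_X\kappa_{2k}(E)\,\omega^{2n-2k}\geq0.\]
\end{theo}

For $k=1$ this is Bogomolov's inequality. The hypothesis on $\Delta(E)$ holds whenever $\Delta(E)$ is a multiple of $c_2(X)$. This covers the bundles attached to the irreducible representations of the holonomy group ${\rm Sp}(n)$, and the rigid modular bundles of \cite{OG}.

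The question of \cite{OSV} asks for a strict inequality. We prove strictness only under a geometric assumption. We regard curve classes as elements of $H^2(X,\BQ)$ by means of $q$.

\begin{theo}\label{theoplane}
Let $X$ be as in Theorem \ref{theotangent}. Assume that $X$ contains a submanifold $P\cong\BP^n$ whose lines have negative square. Then
\[(-1)^nM(X)\geq\frac{1}{4^n\,n!^2}.\]
\end{theo}

\begin{rema}
The negativity assumption holds if $X$ is projective and $P$ is contracted by a projective birational morphism, by the Hodge index theorem. Suitable $S^{[n]}$ and $\Kum_n(A)$ contain copies of $\BP^n$ whose lines have square $-\frac{n+3}{2}$ and $-\frac{n+1}2$ respectively \cite{HT}. So Theorem \ref{theoplane} explains the nonvanishing theorem of \cite{OSV} without any computation on Hilbert schemes.
\end{rema}

Theorems \ref{theotangent} and \ref{theobundle} are deduced from the next statement, in which no symplectic form appears.

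\begin{theo}\label{theodyn}
Let $X$ be a smooth complex projective variety of dimension $2n$ with an automorphism $g$. Assume that the class of an ample line bundle $H$ can be written as
\[c_1(H)=\alpha_++\alpha_-,\qquad g^*\alpha_\pm=\lambda^{\pm1}\alpha_\pm,\]
with $\alpha_\pm\in\NS(X)_\BR$ and $\lambda>1$. Let $E$ be a vector bundle with $c_1(E)\in\BR\alpha_++\BR\alpha_-$. Assume that there are line bundles $U_m$, $m\in\BZ$, such that the bundles $E_m=(g^m)^*E\otimes U_m$ have first Chern class $c_1(E)$ and form a bounded family. Then
\[(-1)^k\int_X\kappa_{2k}(E)\,\alpha_+^{n-k}\alpha_-^{n-k}\geq0\quad\text{for all }0\leq k\leq n.\]
\end{theo}

Let us describe the idea when $k=n$ and $E=T_X$. After reduction modulo $p$, the number $M(X)$ is the leading coefficient of the Euler characteristic of the iterated Frobenius pull-backs of $T_X$. Since $T_X$ is invariant under $g$, a resolution of $T_X$ by line bundles can be moved by powers of $g$ until its terms are arbitrarily close to one of the lines $\BR\alpha_\pm$. After an arbitrarily small twist, one choice of line shows that the cohomology of the Frobenius pull-backs is negligible in degrees $>n$. The other choice does the same in degrees $<n$. Only $H^n$ is left, and this gives the sign.

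Several of the ingredients are known. Frobenius pull-backs were used by Gieseker \cite{Gie} to prove Bogomolov's inequality. Their cohomology was studied by Arapura \cite{Ara} and Totaro \cite{Tot}, and Sun \cite{Sun} obtained inequalities for higher Chern characters under Frobenius semipositivity hypotheses. Self-maps were used to suppress error terms in Riemann--Roch on abelian threefolds in \cite{BMS}. The existence of deformations of $X$ with automorphisms of positive entropy is due to Amerik and Verbitsky \cite{AV3}.

Section \ref{secsmall} spells out the inequalities in small degree. In Section \ref{secred} we reduce Theorems \ref{theotangent} and \ref{theobundle} to Theorem \ref{theodyn}, which is proved in Section \ref{secproof}. Theorem \ref{theoplane} is proved in Section \ref{secplane}. The last section discusses what remains open.

\section{The inequalities in small degree\label{secsmall}}
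By Newton's formulas, the cases $k=2,3,4$ of Theorem \ref{theotangent} read
\begin{gather*}
C(c_2^2-2c_4)\geq0,\qquad C(c_2^3-3c_2c_4+3c_6)\geq0,\\
C(c_2^4-4c_2^2c_4+2c_4^2+4c_2c_6-4c_8)\geq0.
\end{gather*}
If $A_0q^n+A_1q^{n-1}+A_2q^{n-2}+\cdots$ is the Riemann--Roch polynomial of $X$, the formulas of \cite[Section 2]{BS} turn the first one into $2nA_0A_2\leq(n-1)A_1^2$. In dimension $6$ the second one is an inequality between Chern numbers. Its left hand side equals $2240$, $11200$ and $13440$ for $S^{[3]}$, $\Kum_3(A)$ and ${\rm OG}6$ respectively.

Theorem \ref{theobundle} is stronger than Bogomolov's inequality already on fourfolds. Let $X$ be of $K3^{[2]}$ type and write $\td(X)^{1/2}=1+t_2+t_4$, so that $\int_Xt_2^2=\frac{23}{16}$ and $\int_X t_4=\frac{25}{32}$. Suppose that a stable bundle $E$ of rank $r$ satisfies $\kappa(E)\,\td(X)^{1/2}=r(1+st_2+s^2t_4)$ for some $s\in\BQ$. Then
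\[\kappa_2(E)=r(s-1)t_2,\qquad\int_X\kappa_4(E)=\frac r{32}(1-s)(21-25s).\]
Bogomolov's inequality gives $s\leq1$, and Theorem \ref{theobundle} excludes in addition the interval $\frac{21}{25}<s<1$.

For cobordism classes we obtain the following in every dimension.

\begin{coro}
Let $X$ be a hyper-K\"ahler manifold of dimension $2n$ with $b_2(X)\geq5$. Expand its cobordism class in the basis of products of Hilbert schemes of a $K3$ surface $S$. Then the coefficient of $S^{[n]}$ is nonnegative, and it is positive under the assumption of Theorem \ref{theoplane}. The same holds for the coefficient of $\Kum_n(A)$ in the generalized Kummer basis.
\end{coro}
\begin{proof}
As $M$ vanishes on nontrivial products, these coefficients are $M(X)/M(S^{[n]})$ and $M(X)/M(\Kum_n(A))$. The denominators have sign $(-1)^n$ by \cite{OSV}.
\end{proof}

\section{Reduction to Theorem \ref{theodyn}\label{secred}}
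Let $X$ be hyper-K\"ahler with $b_2(X)\geq5$, and let $\Lambda=H^2(X,\BZ)$. We use the following results; see also \cite[Section 2]{AV3}.
\begin{itemize}
\item[(T1)] The period map is surjective on each connected component of the moduli space of marked manifolds. A hyper-K\"ahler manifold with an integral $(1,1)$-class of positive square is projective \cite{Huy}.
\item[(T2)] The monodromy group has finite index in $O(\Lambda)$. A monodromy operator which is a Hodge isometry and sends some K\"ahler class to a K\"ahler class is induced by an automorphism \cite{Ver3}, \cite{Mar1}.
\item[(T3)] There is a constant $\beta_0>0$ such that, on every deformation of $X$, the K\"ahler cone is a connected component of the complement in the positive cone of a set of hyperplanes $z^\perp$, where the $z$ are integral $(1,1)$-classes with $-\beta_0\leq q(z)<0$ \cite{AV1}, \cite{AV2}.
\end{itemize}

The first lemma is a variant of one in \cite[Section 3.2]{AV3}.

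\begin{lemm}\label{lelattice}
Let $(\Lambda_0,q)$ be a nondegenerate lattice of rank at least $4$, and let $\Pi\subset\Lambda_0\otimes\BR$ be a plane of signature $(1,1)$. Let $c\in\Lambda_0$, let $r\geq1$ be an integer and let $\beta>0$. There are primitive rank $2$ sublattices $N\subset\Lambda_0$ of signature $(1,1)$, with $N_\BR$ arbitrarily close to $\Pi$, such that $c\in N+r\Lambda_0$ and $|q(\nu)|>\beta$ for all nonzero $\nu\in N$.
\end{lemm}
\begin{proof}
Choose a prime $l>\beta$, not dividing $2r\,{\rm disc}\,\Lambda_0$, such that ${\rm disc}\,\Lambda_0$ is a square modulo $l$. Then $\Lambda_0\otimes\BZ_l$ contains two orthogonal unimodular hyperbolic planes. Hence it contains orthogonal vectors $v_0,w_0$, independent modulo $l$, with $q(v_0)=l$ and $q(w_0)=-ul$, where $u$ is not a square modulo $l$.

Choose $v,w\in\Lambda_0$ congruent to $v_0,w_0$ modulo $l^2$, with $v\equiv c$ modulo $r$, and with directions close to those of a basis of $\Pi$. This is possible because the directions of the vectors in a coset of a finite index sublattice are dense. Let $N$ be the saturation of $\BZ v+\BZ w$. Then $v,w$ form a basis of $N\otimes\BZ_l$. For a primitive vector $\nu=xv+yw$ of $N$ we have $q(\nu)\equiv l(x^2-uy^2)$ modulo $l^2$. So $q(\nu)$ is a nonzero multiple of $l$.
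\end{proof}

\begin{lemm}\label{lemono}
Let $N\subset\NS(X)$ be a sublattice of signature $(1,1)$ which does not represent $0$, and let $r\geq1$. There is a monodromy operator $\phi$ which is the identity on $N^\perp$ and on $N/rN$, and has eigenvalues $\lambda^{\pm1}$ on $N_\BR$ with $\lambda>1$. It is a Hodge isometry, and its eigenvectors in $N_\BR$ are isotropic.
\end{lemm}
\begin{proof}
By Pell's equation, $N$ has an isometry with eigenvalues $\lambda^{\pm1}$, $\lambda>1$. A power of it acts trivially on $N^*/N$ and $N/rN$, and thus extends to $\Lambda$ by the identity on $N^\perp$. A further power is a monodromy operator by (T2). The last assertions are clear.
\end{proof}

The next lemma is needed only for Theorem \ref{theobundle}. It is due to Verbitsky \cite{Ver1} and Markman \cite[Section 6]{Mar2}, and we recall the argument.

\begin{lemm}\label{letwistor}
Let $E$ be as in Theorem \ref{theobundle}, and let $X'$ be a marked manifold in the same connected component as $X$. There is a diffeomorphism $X'\cong X$, compatible with markings and Chern classes, under which the topological ${\rm PGL}_r$-bundle $\BP(E)$ underlies a holomorphic ${\rm PGL}_r$-bundle $\mathcal P'$ on $X'$. Moreover $H^0(X',{\rm ad}\,\mathcal P')=0$, and $\mathcal P'$ has a Hermite--Einstein connection for some K\"ahler class.
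\end{lemm}
\begin{proof}
Stability is an open condition on the K\"ahler class \cite[Section 5.1]{LT}, so $E$ is stable for some very general K\"ahler class. The twistor line of this class contains a manifold with trivial Picard group. We complete it to a chain of twistor lines from $X$ to $X'$ in which consecutive lines meet at manifolds with trivial Picard group \cite[Section 6]{Mar2}. By analytic continuation, $\Delta(E)$ stays of type $(2,2)$ along the chain.

On the first line, the Hermite--Einstein connection on $\BP(E)$ has ${\rm SU}(2)$-invariant curvature, because $\Delta(E)$ is ${\rm SU}(2)$-invariant \cite{Ver1}. It is therefore integrable and Hermite--Einstein for each complex structure of the line. Holomorphic sections of the adjoint bundle are parallel, so there are none.

At the meeting point with the next line, all sheaves have degree $0$. The adjoint bundle is then polystable for every K\"ahler class. By \cite{AB}, the ${\rm PGL}_r$-bundle has a Hermite--Einstein connection for the class defining the next line, and we continue in the same way.
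\end{proof}

Let $c\in H^{2j}(X)$ be a component of $\kappa(E)$ or of $\kappa(E)\td(X)$. It is a polynomial in characteristic classes of $\BP(E)$ and $T_X$, so it is of Hodge type on each $X'$ in Lemma \ref{letwistor}. If $\sigma$ is the period of $X'$, then $c\cdot\sigma^a=0$ for $2a>2n-j$. Hence the polynomial $\alpha\mapsto\int_Xc\cdot\alpha^{2n-j}$ vanishes to order at least $n-j/2$ along the quadric $q=0$. It is thus zero for odd $j$, and a multiple of $q^{n-j/2}$ for even $j$. So (\ref{eqfujiki}) holds for $\kappa_{2k}(E)$, and
\begin{equation}\label{eqrr}
\int_X\kappa(E)\,\td(X)\,e^\alpha\ \text{ depends only on }q(\alpha).
\end{equation}

\begin{prop}
Theorem \ref{theodyn} implies Theorems \ref{theotangent} and \ref{theobundle}.
\end{prop}
\begin{proof}
For Theorem \ref{theotangent} we put $E=T_X$. Apply Lemma \ref{lelattice} to $\Lambda$, with $c=c_1(E)$, $r={\rm rk}\,E$ and a constant $\beta\geq\beta_0$ to be fixed below. By (T1) there is a projective deformation $X'$ with $\NS(X')=N$. By (T3) its K\"ahler cone is the positive cone. By (T2) the operator $\phi$ of Lemma \ref{lemono} is induced by an automorphism $g$ of $X'$. Choose an ample line bundle $H$ and decompose $c_1(H)=\alpha_++\alpha_-$ into eigenvectors. Then $q(\alpha_\pm)=0$ and $q(\alpha_+,\alpha_-)>0$. For a class $c$ satisfying (\ref{eqfujiki}), polarization gives
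\[\binom{2n-2k}{n-k}\int_{X'}c\cdot\alpha_+^{n-k}\alpha_-^{n-k}=C(c)\,\big(2q(\alpha_+,\alpha_-)\big)^{n-k}.\]
It therefore suffices to find a bundle $E'$ on $X'$ with $\kappa(E')=\kappa(E)$ to which Theorem \ref{theodyn} applies. For Theorem \ref{theotangent} we take $E'=T_{X'}$, since $g^*T_{X'}\cong T_{X'}$.

For Theorem \ref{theobundle}, consider the bundle $\mathcal P'$ of Lemma \ref{letwistor}. Its class in $H^2(X',\BZ/r)$ is, up to sign, the reduction of $c_1(E)$. This is the reduction of a class in $N={\rm Pic}\,X'$, so the Brauer class of $\mathcal P'$ is trivial and $\mathcal P'=\BP(E')$ for a vector bundle $E'$. We have $\kappa(E')=\kappa(E)$. The bundle $E'$ is simple and Hermite--Einstein, hence stable for some K\"ahler class $\omega'$.

Up to a positive factor, slopes with respect to $\omega'$ are given by $q(\,\cdot\,,\omega')$. They depend only on the orthogonal projection of $\omega'$ to $N_\BR$, which lies in the positive cone and so is ample. By openness of stability, $E'$ is stable for some rational ample class.

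We now use \cite[Proposition 3.4]{OG}. It gives a constant $a$, depending only on $r$, $C(\Delta(E))$ and the deformation type, such that stability of $E'$ does not change within a chamber of the ample cone cut out by the hyperplanes $\nu^\perp$ with $\nu\in N$, $-a\leq q(\nu)<0$. We fix $\beta=\max(\beta_0,a)$. Then there are no such hyperplanes, and $E'$ is stable for all ample classes.

Put $\mu=c_1(E')/r$. As $g^*$ is trivial on $N/rN$, there are line bundles $U_m$ of class $\mu-(g^m)^*\mu$. The bundles $E_m=(g^m)^*E'\otimes U_m$ are $H$-stable and have first Chern class $c_1(E')$. Their Hilbert polynomials
\[\chi(E_m\otimes H^t)=\int_{X'}\kappa(E')\,\td(X')\exp\big((g^{-m})^*(\mu+t\,c_1(H))\big)\]
do not depend on $m$, by (\ref{eqrr}). So they form a bounded family \cite[Theorem 3.3.7]{HL}.
\end{proof}

\section{Proof of Theorem \ref{theodyn}\label{secproof}}
\subsection{Cohomological estimates}
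If $P_d\to\cdots\to P_0\to\CG\to0$ is an exact sequence of coherent sheaves on a projective variety of dimension $d$, then splitting it into short exact sequences gives
\begin{equation}\label{eqres}
h^i(\CG)\leq\sum_{j=0}^dh^{i+j}(P_j).
\end{equation}
We also need the algebraic Morse inequality in positive characteristic. It is known (see \cite{Ang}, \cite{BGJKM}), and we include the short proof.

\begin{lemm}\label{lemorse}
Let $Y$ be a smooth projective variety of dimension $d$ over an algebraically closed field. Let $\mathcal A,\mathcal B,W$ be line bundles, with $\mathcal A$ ample and $\mathcal B$ very ample. Then for $0\leq i\leq d$,
\[h^i(Y,\mathcal A^m\otimes\mathcal B^{-m}\otimes W)\leq\frac{\mathcal A^{d-i}\cdot\mathcal B^i}{i!\,(d-i)!}\,m^d+O(m^{d-1}).\]
\end{lemm}
\begin{proof}
Choose general divisors $D_1,\ldots,D_m\in|\mathcal B|$, so that their sum has simple normal crossings, and put $D_I=\bigcap_{s\in I}D_s$. The sequence
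\[0\to\mathcal B^{-m}\to\CO_Y\to\bigoplus_{|I|=1}\CO_{D_I}\to\cdots\to\bigoplus_{|I|=d}\CO_{D_I}\to0\]
is exact. For large $m$, the bundles $\mathcal A^m\otimes W\otimes\mathcal B^{-j}$ with $0\leq j\leq d$ have no higher cohomology. By the Koszul resolution, neither do the sheaves $\mathcal A^m\otimes W|_{D_I}$. The required $h^i$ is thus at most $\binom mi\chi(\mathcal A^m\otimes W|_{D_I})$ with $|I|=i$, and we conclude by Riemann--Roch.
\end{proof}

\subsection{Frobenius pull-backs}
By a \emph{reduction} of a complex projective variety, together with finitely many sheaves and morphisms, we mean a geometric closed fibre of a flat model over a finitely generated $\BZ$-algebra. We always choose it in a dense open subset of the base over which the given smoothness, exactness, (very) ampleness and cohomology vanishing statements persist. Chern numbers do not change under reduction. We write $p$ for the characteristic and $F$ for the absolute Frobenius, which is flat on a smooth variety. We have $F^*L=L^p$ for a line bundle $L$, and $\ch_i(F^*E)=p^i\ch_i(E)$ by the splitting principle.

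For nef real classes $A,B$ on a variety $Y$ of dimension $2k$, put
\[\delta(A,B)=\sum_{i=k+1}^{2k}\int_YA^{2k-i}B^i.\]

\begin{prop}\label{profrob}
Let $Y$ be a smooth complex projective variety of dimension $2k$, let $E$ be a vector bundle on $Y$, and let $\gamma\in\NS(Y)_\BR$. Suppose given exact sequences
\[L_{2k}^{\oplus r_{2k}}\to\cdots\to L_0^{\oplus r_0}\to E\to0,\qquad
(L'_{2k})^{\oplus r'_{2k}}\to\cdots\to(L'_0)^{\oplus r'_0}\to E^\vee\to0,\]
where the $L_j,L_j'$ are line bundles, and nef real classes $A_j,B_j,A_j',B_j'$ with
\[\gamma+c_1(L_j)=A_j-B_j,\qquad-\gamma+c_1(L_j')=A_j'-B_j'.\]
Then
\[(-1)^k\int_Y\ch(E)\,e^\gamma\geq-\sum_{j=0}^{2k}\big(r_j\,\delta(A_j,B_j)+r_j'\,\delta(A_j',B_j')\big).\]
\end{prop}
\begin{proof}
Both sides are continuous in the real classes. Adding a small ample class to all of $A_j,B_j,A_j',B_j'$ and then perturbing, we may assume that these classes are ample and rational, and that $\gamma$ is rational. Choose an integer $s>0$ and line bundles $\Gamma,\mathcal B_j,\mathcal B_j'$ of classes $s\gamma,sB_j,sB_j'$, with $\mathcal B_j,\mathcal B_j'$ very ample. The line bundles
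\[\mathcal A_j=\Gamma\otimes L_j^s\otimes\mathcal B_j,\qquad\mathcal A_j'=\Gamma^{-1}\otimes(L_j')^s\otimes\mathcal B_j'\]
are ample, of classes $sA_j,sA_j'$. We pass to a reduction of all these data.

Write $Q=p^e=ms+t$ with $0\leq t<s$, and put $\CG=(F^e)^*E\otimes\Gamma^m$. By Riemann--Roch,
\begin{equation}\label{eqchi}
\chi(\CG)=Q^{2k}\int_Y\ch(E)\,e^\gamma+O(Q^{2k-1})\quad\text{as }e\to\infty.
\end{equation}
The first exact sequence gives a resolution of $\CG$ whose $j$-th term is a sum of $r_j$ copies of
\[L_j^Q\otimes\Gamma^m=\mathcal A_j^m\otimes\mathcal B_j^{-m}\otimes L_j^t.\]
As $t$ takes finitely many values, (\ref{eqres}) and Lemma \ref{lemorse} give
\[\sum_{i>k}h^i(\CG)\leq Q^{2k}\sum_jr_j\,\delta(A_j,B_j)+O(Q^{2k-1}).\]
The second sequence gives a resolution of $\CG^\vee\otimes K_Y$ by sums of copies of $(\mathcal A_j')^m\otimes(\mathcal B_j')^{-m}\otimes(L_j')^t\otimes K_Y$. By Serre duality and the same argument,
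\[\sum_{i<k}h^i(\CG)\leq Q^{2k}\sum_jr_j'\,\delta(A_j',B_j')+O(Q^{2k-1}).\]
Finally $(-1)^k\chi(\CG)\geq-\sum_{i\neq k}h^i(\CG)$. We compare with (\ref{eqchi}) and let $e$ tend to infinity.
\end{proof}

\subsection{Moving a resolution by the automorphism}
\begin{proof}[Proof of Theorem \ref{theodyn}]
The classes $\alpha_\pm=\lim_{m\to+\infty}\lambda^{-m}(g^{\pm m})^*c_1(H)$ are nef. Since $g^*$ preserves intersection numbers,
\begin{equation}\label{eqvan}
\int_X\alpha_+^i\alpha_-^{2n-i}=0\quad\text{for }i\neq n.
\end{equation}
The case $k=0$ is clear, so let $k\geq1$. Put $\mu=c_1(E)/{\rm rk}\,E$. Then $c_1(U_m)=\mu-(g^m)^*\mu$.

The bundles $E_m$ and $E_m^\vee$ form a bounded family. For every large enough integer $a_0$, their twists by $H^{a_0}$ are all globally generated, and the kernels of the evaluation maps again form a bounded family of vector bundles. Iterating, we find integers $a_0,\ldots,a_{2n}$, \emph{independent of $m$}, such that each $E_m$ and each $E_m^\vee$ has a resolution whose $j$-th term is a sum of copies of $H^{-a_j}$, for $0\leq j\leq2n$. We may take the $a_j$ so large that
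\[a_jc_1(H)+\mu=x_j\alpha_++y_j\alpha_-,\qquad a_jc_1(H)-\mu=x_j'\alpha_++y_j'\alpha_-\]
with $x_j,y_j,x_j',y_j'>0$.

Twist the resolution of $E_m$ by $U_m^{-1}$ and pull it back by $g^{-m}$. This gives a resolution of $E$ by sums of copies of line bundles $L_j$ with
\[c_1(L_j)-\mu=-(g^{-m})^*(a_jc_1(H)+\mu)=-\lambda^{-m}x_j\alpha_+-\lambda^my_j\alpha_-.\]
In the same way, $E_{m'}^\vee$ gives a resolution of $E^\vee$ by sums of copies of line bundles $L_j'$ with
\[c_1(L_j')+\mu=-\lambda^{-m'}x_j'\alpha_+-\lambda^{m'}y_j'\alpha_-.\]
Fix $\epsilon>0$ and put $\gamma=-\mu+\epsilon(\alpha_--\alpha_+)$. Choose $m\ll0$ and $m'\gg0$ such that $\lambda^my_j<\epsilon$ and $\lambda^{-m'}x_j'<\epsilon$ for all $j$. Then
\[\gamma+c_1(L_j)=u_j\alpha_--v_j\alpha_+,\qquad-\gamma+c_1(L_j')=u_j'\alpha_+-v_j'\alpha_-\]
with $u_j,v_j,u_j',v_j'>0$. From now on these two resolutions are fixed.

Let $D_\pm$ be rational ample classes. Let $Y\subset X$ be a smooth complete intersection of $n-k$ divisors in a multiple of $D_+$ and $n-k$ divisors in a multiple of $D_-$; for $k=n$ we take $Y=X$. The two resolutions are locally split, so they stay exact on $Y$. We apply Proposition \ref{profrob} on $Y$ with
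\[A_j=u_j\alpha_-,\quad B_j=v_j\alpha_+,\quad A_j'=u_j'\alpha_+,\quad B_j'=v_j'\alpha_-.\]
Both sides of the resulting inequality are integrals over $Y$ of fixed classes on $X$. We may therefore replace the class of $Y$ by $D_+^{n-k}D_-^{n-k}$, and then let $D_\pm$ tend to $\alpha_\pm$. In the limit, the right hand side is a linear combination of the numbers
\[\int_X\alpha_\mp^{2k-i}\alpha_\pm^i\cdot\alpha_+^{n-k}\alpha_-^{n-k},\qquad i>k,\]
which vanish by (\ref{eqvan}). Hence
\[(-1)^k\int_X\kappa(E)\,e^{\epsilon(\alpha_--\alpha_+)}\,\alpha_+^{n-k}\alpha_-^{n-k}\geq0,\]
and the theorem follows by letting $\epsilon$ tend to $0$.
\end{proof}

\section{Proof of Theorem \ref{theoplane}\label{secplane}}
We bound the middle cohomology of the Frobenius pull-backs of $T_X$ from below by restricting to a thickening of $P$. The presence of $P$ forces us to work with Picard rank $3$, where Lemma \ref{lemorse} no longer suffices. Note that $P$ is Lagrangian, since it has no holomorphic $2$-forms. Thus $N_{P/X}\cong\Omega_P$.

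\subsection{An automorphism preserving $P$}
Let $R\in\Lambda$ be a positive multiple of the class of a line in $P$, so that $q(R)<0$.

\begin{lemm}\label{leplane}
After a small deformation of $(X,P)$, the manifold $X$ is projective and has the following properties. There is a sublattice $N\subset\NS(X)\cap R^\perp$ of signature $(1,1)$, and an automorphism $g$ with $g(P)=P$. The plane $N_\BR$ is spanned by nef isotropic classes $\alpha_\pm$ with $g^*\alpha_\pm=\lambda^{\pm1}\alpha_\pm$, $\lambda>1$.
\end{lemm}
\begin{proof}
Write a K\"ahler class as $h_0-cR$ with $h_0\perp R$. It is positive on lines, so $c>0$. Choose $0<\eta<1$ with $q(h_0)>(1+\eta)c^2|q(R)|$. As $b_2\geq5$, the class $h_0$ lies in a plane $\Pi\subset H^{1,1}(X,\BR)\cap R^\perp$ of signature $(1,1)$. Apply Lemma \ref{lelattice} to $\Lambda_0=\Lambda\cap R^\perp$ with $\beta=q(R)^2\beta_0/\eta$, taking $N_\BR$ very close to $\Pi$.

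By the local Torelli theorem, we can deform $X$ slightly so that $\NS(X)_\BQ=N_\BQ\oplus\BQ R$. It is then projective by (T1). The submanifold $P$ deforms with $X$, since the period remains orthogonal to $R$ \cite{Voi}. By openness of the K\"ahler condition, $h-cR$ is K\"ahler for some $h\in N_\BR$ with $q(h)>(1+\eta)c^2|q(R)|$.

We claim that no class $z$ as in (T3) is orthogonal to a class $h'-cR$ with $h'\in N_\BR$ and $q(h')=q(h)$. Write $z=\nu+aR$ with $\nu\in N_\BQ$. The claim is clear if $\nu=0$. Otherwise $q(R)\nu$ is a nonzero element of $N$, so $|q(\nu)|>\beta_0/\eta$. Since $q(\nu)\geq q(z)\geq-\beta_0$, we get $q(\nu)>\beta_0/\eta$. If $z$ were orthogonal to $h'-cR$, the Hodge index inequality would give
\[q(h')\,q(\nu)\leq q(h',\nu)^2=c^2a^2q(R)^2\leq c^2|q(R)|\,(q(\nu)+\beta_0).\]
This implies $\eta\,q(\nu)<\beta_0$, a contradiction.

By the claim and (T3), the class $h'-cR$ is K\"ahler for all $h'$ on the branch of the hyperbola $q(h')=q(h)$ through $h$. So the operator $\phi$ of Lemma \ref{lemono} sends $h-cR$ to a K\"ahler class, and by (T2) it is induced by an automorphism $g$. The eigenvectors $\alpha_\pm=\lim_{m\to+\infty}\lambda^{-m}(g^{\pm m})^*(h-cR)$ are nef.

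Since $g^*R=R$, the subvarieties $g^m(P)$ all have the same Hilbert polynomial. They are isolated points of the Hilbert scheme, because $H^0(P,\Omega_P)=0$. So there are finitely many of them, and we replace $g$ by a power.
\end{proof}

\subsection{A vanishing theorem}
We keep the notation of Lemma \ref{leplane}. We will use Verbitsky's vanishing theorem \cite{Ver2} in the following form: if $G$ is a line bundle on $X$ and $q(c_1(G),\omega)>0$ for some K\"ahler class $\omega$, then $H^i(X,G)=0$ for $i>n$. The use of a resolution of the diagonal in the next proof follows \cite{Ara} and \cite{Tot}.

\begin{prop}\label{provan}
Let $L$ be a line bundle of class $a\alpha_--b\alpha_+$ with $a,b>0$, and let $\CF$ be a coherent sheaf with $g^*\CF\cong\CF$. On a general reduction of $X$, for every $e_0\geq0$ we have
\[H^i\big((F^{e+e_0})^*\CF\otimes L^{p^e}\big)=0\quad\text{for }i>n\text{ and }e\gg0.\]
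\end{prop}
\begin{proof}
We identify line bundles on $X$ with their classes. Choose ample line bundles $H_1,H_2,H_3$ forming a basis of $\NS(X)_\BQ$, and let $H$ be their tensor product. Choose a resolution of $\CO_\Delta$ on $X\times X$ whose $j$-th term is a sum of copies of $H^{-a_j}\boxtimes H^{-a_j}$, for $0\leq j\leq4n$. Choose also a resolution of $\CF$ whose $l$-th term is a sum of copies of $H^{-b_l}$, for $0\leq l\leq2n$. Fix an integer $c$ larger than all the $a_j+b_l$, and let
\[\Theta=\{\theta_1H_1+\theta_2H_2+\theta_3H_3\ :\ c\leq\theta_1,\theta_2,\theta_3<c+1\}.\]
Every real class is of the form $G+\theta$, with $G$ an integral combination of $H_1,H_2,H_3$ and $\theta\in\Theta$.

For $\tau\geq ab$, consider the compact set
\[K=\{t\alpha_--s\alpha_+\ :\ \tau\leq t\leq\lambda\tau,\ 0\leq s\leq1\}.\]
The decompositions $G+\theta$ of the elements of $K$ involve only a finite set $\Sigma$ of line bundles $G$. For these we have
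\[q(G-a_jH,\alpha_+)=t\,q(\alpha_-,\alpha_+)-q(\theta+a_jH,\alpha_+).\]
We fix $\tau$ so large that this is always positive. Since $\alpha_+$ is a limit of K\"ahler classes, Verbitsky's theorem gives
\begin{equation}\label{eqG}
H^i(G\otimes H^{-a_j})=0\quad\text{for }i>n,\ G\in\Sigma,\ 0\leq j\leq4n.
\end{equation}
These are finitely many conditions. We pass to a reduction on which they hold, and to which $g$, the isomorphism $g^*\CF\cong\CF$, the two resolutions, and ${\rm Pic}\,X$ with its $g$-action specialize. This choice does not depend on $e_0$.

Given $e_0$, choose $m\in\BZ$ such that $t=a\lambda^{-m}p^{-e_0}$ lies in $[\tau,\lambda\tau]$. Then $b\lambda^mp^{-e_0}=ab/(tp^{2e_0})\leq1$, so the class $p^{-e_0}(g^m)^*L$ lies in $K$. We can thus write
\[(g^m)^*L=G^{p^{e_0}}\otimes W,\qquad G\in\Sigma,\quad W\in p^{e_0}\Theta.\]
Each line bundle $W\otimes H^{-(a_j+b_l)p^{e_0}}$ is a positive rational combination of $H_1,H_2,H_3$, so it is ample on the reduction. Put
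\[\mathcal S=(F^{e+e_0})^*\CF\otimes W^{p^e},\qquad\mathcal S'=(F^{e+e_0})_*\mathcal S.\]
The sheaf $\mathcal S\otimes H^{-a_jp^{e+e_0}}$ is resolved by sums of $p^e$-th powers of these ample line bundles. By (\ref{eqres}) and Serre vanishing, it has no higher cohomology for $e\gg0$. By the projection formula, the same is true of $\mathcal S'\otimes H^{-a_j}$.

Now tensor the resolution of $\CO_\Delta$ with $G\boxtimes\mathcal S'$. It stays exact, since $\CO_\Delta$ and all the terms are flat over the second factor. By (\ref{eqG}) and the K\"unneth formula, the terms $(G\otimes H^{-a_j})\boxtimes(\mathcal S'\otimes H^{-a_j})$ have no cohomology in degrees $>n$. So for $i>n$,
\[0=H^i(G\otimes\mathcal S')=H^i\big((F^{e+e_0})^*\CF\otimes((g^m)^*L)^{p^e}\big).\]
We conclude by pulling back by $g^{-m}$, which commutes with $F$ and preserves $\CF$.
\end{proof}

\subsection{The contribution of $P$}
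\begin{proof}[Proof of Theorem \ref{theoplane}]
The Milnor genus is a deformation invariant, so we may assume that we are in the situation of Lemma \ref{leplane}. Choose $L\in N$ of class $a\alpha_--b\alpha_+$ with $a,b>0$. It is trivial on $P$, since it is orthogonal to $R$. Let $\CF$ be the kernel of the surjection $T_X\to N_{P/X}\cong\Omega_P$. It satisfies $g^*\CF\cong\CF$.

Choose a reduction on which Proposition \ref{provan} holds for $(T_X,L,g)$, for $(\CF,L,g)$ and for $(T_X^\vee,L^{-1},g^{-1})$. In the last case the roles of $\alpha_+$ and $\alpha_-$ are exchanged. Fix $e_0$, let $e$ be large, and put $Q=p^{e+e_0}$. For a coherent sheaf $\CG$, write
\[\Phi(\CG)=(F^{e+e_0})^*\CG\otimes L^{p^e}.\]
The functor $\Phi$ is exact and preserves supports. By Proposition \ref{provan} and Serre duality, $\Phi(T_X)$ has cohomology only in degree $n$. Hence
\begin{equation}\label{eqhn}
h^n(\Phi(T_X))=(-1)^nQ^{2n}\int_X\ch(T_X)\exp\big(p^{-e_0}c_1(L)\big)+O(Q^{2n-1}).
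\end{equation}

We regard sheaves on $P$ as sheaves on $X$. Since $H^{n+1}(\Phi(\CF))=0$, the map $H^n(\Phi(T_X))\to H^n(\Phi(\Omega_P))$ is surjective. The Euler sequence gives a morphism $\Omega_P\to\CO_P(-1)$ whose cokernel is supported at a point. Put $\CW=\Phi(\CO_P(-1))$, and let $I$ be the ideal sheaf of $P$. As $H^n$ is right exact on sheaves supported on $P$, we get for all $j\geq0$
\begin{equation}\label{eqlow}
h^n(\Phi(T_X))\geq h^n(\CW)\geq h^n(\CW/I^{j+1}\CW).
\end{equation}

The sheaf $\CW$ is a line bundle on the subscheme defined by the $Q$-th powers of the local sections of $I$, and its restriction to $P$ is $\CO_P(-Q)$. Since $I/I^2\cong T_P$, we have for $j<Q$
\[I^j\CW/I^{j+1}\CW\cong{\rm Sym}^jT_P\otimes\CO_P(-Q).\]
The Euler sequence gives, in any characteristic, an exact sequence
\[0\to\CO_P(j-1-Q)^{\oplus\binom{n+j-1}{n}}\to\CO_P(j-Q)^{\oplus\binom{n+j}n}\to{\rm Sym}^jT_P\otimes\CO_P(-Q)\to0.\]
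So this sheaf has cohomology only in degrees $n-1$ and $n$, and its Euler characteristic is $(-1)^n(w_j-w_{j-1})$, where
\[w_j=\binom{n+j}{n}\binom{Q-j-1}{n},\qquad w_{-1}=0.\]
It follows that $\CW/I^{j+1}\CW$ also has cohomology only in degrees $n-1$ and $n$, with Euler characteristic $(-1)^nw_j$. Thus $h^n(\CW/I^{j+1}\CW)\geq w_j$. For $j=\lfloor Q/2\rfloor$ we have $w_j\sim Q^{2n}/(4^nn!^2)$. Letting $e$ tend to infinity in (\ref{eqhn}) and (\ref{eqlow}), we obtain
\[(-1)^n\int_X\ch(T_X)\exp\big(p^{-e_0}c_1(L)\big)\geq\frac1{4^n\,n!^2}.\]
The theorem follows by letting $e_0$ tend to infinity.
\end{proof}

\section{Remarks and open questions}
Three parts of the questions on Chern characters raised in \cite{OSV} are not settled here.

\vspace{0.3cm}

(a) {\bf Strict positivity.} Theorem \ref{theodyn} cannot give a strict inequality by itself. Let $S$ be a $K3$ surface with N\'eron--Severi lattice $\langle4\rangle\oplus\langle-8\rangle\oplus\langle-4\rangle$. It has no $(-2)$-classes, so Lemma \ref{lemono}, applied to the first two summands, yields an automorphism $g$ of $S$. Theorem \ref{theodyn} applies to the tangent bundle of $S\times S$ with the automorphism $g\times g$, but $M(S\times S)=0$. A proof of strictness for all hyper-K\"ahler manifolds has to use irreducibility. In Theorem \ref{theoplane}, this role is played by $P$.

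\begin{question}
Let $X$ and $E$ be as in Theorem \ref{theobundle}, with ${\rm rk}\,E\geq2$. Are all the inequalities strict?
\end{question}

(b) {\bf Products of Chern characters.} It is also asked in \cite{OSV} whether all the numbers $\int_X\ch_{2k_1}(T_X)\cdots\ch_{2k_s}(T_X)$ have sign $(-1)^n$. Applied to $T_X^{\otimes s}$ and to other tensor bundles, our argument gives the sign of certain linear combinations of these numbers, but not of each one. Invariance under an automorphism does not control the sign of a product. In the example above, let $a\in\NS(S)$ generate the last summand, which is fixed by $g$, and let $a_1,a_2$ be its two pull-backs to $S\times S$. Let $L_\pm$ have class $a_1\pm a_2$, and put $E_\pm=L_\pm\oplus L_\pm^{-1}$. Both bundles satisfy the hypotheses of Theorem \ref{theodyn}, and yet
\[\int_{S\times S}\ch_2(E_+)\,\ch_2(E_-)=\int_{S\times S}(a_1^2-a_2^2)^2=-32.\]

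(c) {\bf Small second Betti number.} All known hyper-K\"ahler manifolds have $b_2\geq7$. In Theorems \ref{theotangent} and \ref{theobundle}, the assumption $b_2\geq5$ enters through (T3). When $b_2=3$ the Picard rank is at most $1$, so there is no automorphism as in Theorem \ref{theodyn}.

\begin{question}
Is there a Hodge-theoretic proof of Theorem \ref{theobundle}, valid for all values of $b_2$?
\end{question}

\end{document}
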